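\documentclass{amsart}

\usepackage[margin=1.3in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[colorlinks=true,citecolor=blue,linkcolor=red,urlcolor=black]{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{defn}[theorem]{Definition}
\theoremstyle{definition}
\newtheorem{question}[theorem]{Question}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\Hy}{\mathbb{H}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cW}{\mathcal{W}}

\title{The cusp types of a single arithmetic hyperbolic manifold}
\author{Claude}
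\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
For all sufficiently large $n$, we determine which sets of flat $n$-manifolds occur as the set of cusp cross-sections of an arithmetic hyperbolic $(n+1)$-manifold. There are two conditions: the set must contain the torus, and its holonomy groups must be compatible at every prime. These conditions are sufficient for every $n\geq 2$. In particular, every flat manifold other than the torus is the only non-toral cusp type of some arithmetic manifold, while in high dimensions it is never the only cusp type. We also exhibit pairs of flat manifolds that appear in every arithmetic commensurability class but never in the same arithmetic manifold.

The main tools are Siegel's mass formula and a construction of finite covers with prescribed cusp groups.
\end{abstract}
\maketitle

\section{Introduction}
This paper asks which flat manifolds can appear together as the cusps of one arithmetic hyperbolic manifold. The subject begins with the conjecture of Farrell and Zdravkovska that each flat manifold is the cross-section of a hyperbolic manifold with a single cusp \cite{FZ}. Long and Reid disproved this for orientable manifolds \cite{LR00}. On the other hand, every flat manifold is \emph{one of} the cusp cross-sections of some arithmetic manifold \cite{LR02,McR}. Following Sell's work on hyperbolic $4$-manifolds \cite{Sell}, McCoy and Sell found an algebraic criterion for a flat manifold to appear in a given arithmetic commensurability class \cite{MS24}. They used it to produce flat manifolds confined to one class and pairs of flat manifolds sharing no class \cite{MS25}. The low-dimensional cases are worked out in \cite{GMS}.

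These results locate one cusp somewhere in a commensurability class. They do not say what the other cusps of the same manifold are, or whether two flat manifolds from the same class can appear together. For a hyperbolic manifold $M$, let $\cC(M)$ be the set of diffeomorphism types of its cusp cross-sections. Our aim is to find all the possibilities for $\cC(M)$ when $M$ is arithmetic.

Let $q$ be an isotropic quadratic form of signature $(n+1,1)$ on $V=\Q^{n+2}$, where $n\geq 2$. A \emph{$q$-realization} of a closed flat $n$-manifold $B$ is an orthogonal splitting $V=V_0\oplus U$, with $U$ a hyperbolic plane, together with a rational holonomy representation $H_B\to O(V_0)$. It exhibits the holonomy group $H_B$ as a subgroup of $O(q;\Q)$ acting trivially on $U$. The criterion of \cite{MS24} says that $B$ appears in the commensurability class defined by $q$ if and only if it has a $q$-realization.

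\begin{defn}\label{def:compatible}
A set $\cS$ of flat $n$-manifolds is \emph{$q$-compatible} if its members have $q$-realizations with the following property: for each prime $p$, a single compact subgroup of $O(q;\Q_p)$ contains a conjugate of $H_B$ for every $B\in\cS$.
\end{defn}

The set $\cS$ is finite by Bieberbach's theorem, so for given realizations the condition is automatic at all but finitely many primes. Our main result is the following classification.

\begin{theorem}\label{thm:main}
There is an integer $n_0$ such that the following holds for all $n\geq n_0$ and all rational forms $q$ of signature $(n+1,1)$. A set $\cS$ of flat $n$-manifolds equals $\cC(M)$ for some manifold $M$ in the commensurability class defined by $q$ if and only if $\cS$ is $q$-compatible and contains the torus $T^n$.
\end{theorem}

The existence half needs no restriction on the dimension.

\begin{theorem}\label{thm:realize}
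Let $n\geq 2$ and let $\cS$ be a $q$-compatible set containing $T^n$. Then the commensurability class defined by $q$ contains a manifold $M$ with $\cC(M)=\cS$. If all members of $\cS$ are orientable, then $M$ can be chosen orientable. If $\cS\neq\{T^n\}$, then the tori can be made an arbitrarily small proportion of the cusps of $M$.
\end{theorem}

For example, this applies to $q=x_1^2+\dots+x_{n+1}^2-x_{n+2}^2$ and any set, containing $T^n$, of flat manifolds whose holonomy acts by signed permutation matrices. Although the tori can be made rare, in high dimensions they cannot be removed.

\begin{theorem}\label{thm:torus}
There is an integer $n_0$ such that for $n\geq n_0$ every non-compact arithmetic hyperbolic $(n+1)$-manifold has a cusp with cross-section $T^n$.
\end{theorem}

In high dimensions, then, the absence of a torus cusp is enough to show that a manifold is not arithmetic. We also see how close an arithmetic manifold can come to having a single prescribed cusp type.

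\begin{cor}\label{cor:single}
Let $B$ be a flat $n$-manifold with $n\geq 2$. Every arithmetic commensurability class in which $B$ appears contains a manifold $M$ with $\cC(M)=\{B,T^n\}$. For $n\geq n_0$, there is an arithmetic manifold with $\cC(M)=\{B\}$ if and only if $B=T^n$.
\end{cor}

The non-arithmetic cusp pairs of \cite{MS25} cannot appear in the same arithmetic manifold because they share no commensurability class. Compatibility is a finer obstruction.

\begin{theorem}\label{thm:pairs}
For all sufficiently large $n$ there are flat $n$-manifolds $B_1$ and $B_2$, each appearing in every commensurability class of non-compact arithmetic hyperbolic $(n+1)$-manifolds, such that no arithmetic manifold has both as cusp cross-sections.
\end{theorem}

\subsection*{Proof of Theorem~\ref{thm:main}}
The theorem combines three results.
\begin{enumerate}[(i)]
\item Lemma~\ref{lem:necessary} shows that $\cC(M)$ is always $q$-compatible.
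\item Theorem~\ref{thm:realize} is proved in Section~\ref{sec:covers}. The difficulty is to destroy the holonomy of the unwanted cusps in a finite cover while leaving the chosen cusps intact. Wise's special quotient theorems \cite{Wise} prescribe cusp groups only inside unspecified finite-index subgroups, which need not retain any holonomy. Theorem~\ref{thm:covers} replaces this hypothesis with a lower bound on displacement. Its proof uses the coning construction of Mosher--Sageev and Fujiwara--Manning \cite{MoSa,FM} and, as in \cite{EG}, a cubulation by walls that avoid the cusps. We construct such walls in Section~\ref{sec:barriers}. For hyperbolic $3$-manifolds they are provided by the closed quasi-Fuchsian surfaces of \cite{MZ,BC}.
\item Theorem~\ref{thm:torus} is proved in Section~\ref{sec:torus}. Bannai used the mass formula to show that most unimodular lattices of large rank have no automorphisms other than $\pm1$ \cite{Bannai}, and Biermann treated fixed rank and large determinant \cite{Biermann}. We follow their strategy, but need an estimate that is uniform in both rank and determinant. Compare Stover's theorem that arithmetic orbifolds of dimension at least $30$ have more than one cusp \cite{Stover}.
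\end{enumerate}

\subsection*{Remaining dimensions}
Some restriction on $n$ is needed in Theorem~\ref{thm:torus}. The Gieseking manifold is arithmetic and its only cusp is a Klein bottle, and hyperbolic $4$-manifolds with a single non-toral cusp type are constructed in \cite{FKS,CR}. Our proof gives a very large $n_0$, which we have not tried to optimize. For $n<n_0$ the sets containing $T^n$ are still classified by Lemma~\ref{lem:necessary} and Theorem~\ref{thm:realize}, but the other sets are not.

\begin{question}
What is the largest dimension of a non-compact arithmetic hyperbolic manifold without a torus cusp?
\end{question}

We do not control the total number of cusps, and we do not settle the Farrell--Zdravkovska problem for non-arithmetic manifolds. The following question would be a step in that direction.

\begin{question}
Which flat manifolds $B$ occur as exactly one cusp of an arithmetic manifold whose other cusps are all tori?
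\end{question}

\section{Preliminaries}
\subsection{Lattices}
Write $(\cdot\,,\cdot)$ for the bilinear form with $(v,v)=q(v)$, and $L^*$ for the dual of a lattice $L$. Call $L$ \emph{reduced} if $L\subset L^*$ and $L^*/L$ has square-free exponent. A group of isometries that preserves a lattice also preserves a reduced one. Indeed, start with an integral invariant lattice and replace $L$ by $L+(pL^*\cap p^{-1}L)$ as long as $p^2$ divides the exponent. The same applies over $\Q_p$.

The group $SO(q;\A_f)$ of finite adelic points acts on the lattices in $V$.

\begin{lemma}\label{lem:approx}
Let $U\subset V$ be a hyperbolic plane, let $L\subset V$ be a lattice and let $h\in SO(q;\A_f)$. Then there are $a\in SO(U;\A_f)$ and $\gamma\in SO(q;\Q)$ such that $ahL=\gamma L$.
\end{lemma}
\begin{proof}
The element of $SO(U)$ with eigenvalues $t,t^{-1}$ has spinor norm $t$. So we can choose $a$ such that $ah$ has trivial spinor norm at every prime, and hence lifts to $\mathrm{Spin}(q;\A_f)$. By strong approximation, $\mathrm{Spin}(q;\Q)$ is dense in this group. The stabilizer of $L$ is open, and the lemma follows.
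\end{proof}

\subsection{Arithmetic hyperbolic manifolds}
Let $\Hy=\Hy^{n+1}$ be the hyperboloid model for $q$, with isometry group $O^+(q;\R)$. The commensurability class defined by $q$ consists of the manifolds $\Hy/\Gamma$ with $\Gamma$ torsion-free and commensurable with $O^+(q;\Z)$. Every non-compact arithmetic hyperbolic manifold arises in this way. The \emph{cusp points} of $\Gamma$ are the rational isotropic lines.

If $e\in V$ is isotropic and $V=V_0\oplus U$ with $U$ a hyperbolic plane containing $e$, then the stabilizer of $e$ in $O(q;\Q)$ is $V_0\rtimes O(V_0)$. It acts by Euclidean isometries on each horosphere centred at $e$.

\begin{lemma}\label{lem:rational}
For $\Gamma$ as above, the group $\Gamma_\Q=\Gamma\cap O(q;\Q)$ preserves a reduced lattice and contains the $\Gamma$-stabilizer of every cusp point.
\end{lemma}
\begin{proof}
The first claim holds because $\Gamma_\Q$ is a group of rational matrices commensurable with $O^+(q;\Z)$. Every finite-index subgroup of $O^+(q;\Z)$ spans the algebra $\mathrm{End}(V)$. Hence each $\gamma\in\Gamma$ normalizes $\mathrm{End}(V)$, and so is a real multiple of a rational matrix. If $\gamma$ stabilizes the cusp point $\Q e$, then $\gamma e=e$, so the multiple is rational.
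\end{proof}

We use two deep results. The first is due to Bergeron, Haglund and Wise.

\begin{theorem}[\cite{BHW}]\label{thm:gferf}
Let $L\subset V$ be a lattice. Every geometrically finite subgroup of $O^+(L)$ is an intersection of finite-index subgroups.\qed
\end{theorem}

The second combines the boundary criterion of Bergeron and Wise with Agol's theorem.

\begin{theorem}[\cite{BW,Agol}]\label{thm:cubulate}
Let $G$ be a word-hyperbolic group. Suppose that for any distinct $u,v\in\partial G$ there is a quasiconvex codimension-one subgroup $\Theta$ and a partition of $\partial G\setminus\partial\Theta$ into two $\Theta$-invariant open sets, one containing $u$ and the other $v$. Then $G$ is virtually special. In particular, it has a torsion-free normal subgroup of finite index.\qed
\end{theorem}

A \emph{horoball system} for $O^+(L)$ is an invariant family of open horoballs with disjoint closures, one at each cusp point. The group acts cocompactly on their complement. Given a horoball system, call a subgroup fixing a cusp point \emph{long} if each of its non-trivial elements moves every point of the corresponding horosphere a Euclidean distance greater than $2\pi$.

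\section{Compatible sets}
We first show that compatibility is the condition for a set of flat manifold groups to fit into one arithmetic group.

\begin{lemma}\label{lem:necessary}
If $M=\Hy/\Gamma$ lies in the commensurability class defined by $q$, then $\cC(M)$ is $q$-compatible.
\end{lemma}
\begin{proof}
Let $\Pi\leq\Gamma$ be the group of a cusp with cross-section $B$. By Lemma~\ref{lem:rational} we have $\Pi\leq V_0\rtimes O(V_0)$ for a suitable splitting $V=V_0\oplus U$. The linear parts of the elements of $\Pi$ form a $q$-realization $H_B\leq O(V_0)$.

Fix a prime $p$. The group $\Gamma_\Q$ is bounded in $O(q;\Q_p)$, so it fixes a point $z$ of the Bruhat--Tits building \cite{Tits}. The stabilizer of $z$ is compact, and it suffices to show that it contains a conjugate of $H_B$.

Choose $a\in SO(U;\Q_p)$ such that $a^{-k}va^k\to1$ as $k\to\infty$ for all translations $v\in V_0\otimes\Q_p$. Every point of the building lies in the apartment of a maximal split torus of the parabolic subgroup stabilizing the cusp point. Such a torus is conjugate, by a translation, to one containing $SO(U)$. So there is a translation $u$ such that $z'=uz$ lies on an axis of $a$. The endpoint $\xi=\lim a^kz'$ of this axis is fixed by $(V_0\otimes\Q_p)\rtimes O(V_0)$.

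Each $\gamma\in u\Pi u^{-1}$ fixes $z'$ and $\xi$, and hence the ray between them. Thus $a^{-k}\gamma a^k$ fixes $z'$ for all $k\geq0$. These elements converge to the linear part of $\gamma$. Therefore $H_B$ fixes $z'$, and $u^{-1}H_Bu$ fixes $z$.
\end{proof}

\begin{lemma}\label{lem:common}
Let $\cS$ be $q$-compatible. Then there is an integral lattice $L\subset V$ with the following property. For every horoball system and every $B\in\cS$, the group $O^+(L)$ contains a long subgroup isomorphic to $\pi_1(B)$.
\end{lemma}
\begin{proof}
Fix realizations as in Definition~\ref{def:compatible} and start with any lattice. Its localization at $p$ is preserved by all the groups $H_B$, except for finitely many $p$. At each exceptional prime, replace the localization by a lattice preserved by the compact subgroup in the definition. Let $L$ be the resulting lattice, multiplied by an integer to make it integral.

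Fix $B\in\cS$, with splitting $V=V_0\oplus U$. By construction $H_B$ preserves $hL$ for some $h\in O(q;\A_f)$. Since $O(U)$ commutes with $H_B$, we may assume $h\in SO(q;\A_f)$. For the same reason, $H_B$ preserves the lattice $ahL=\gamma L$ of Lemma~\ref{lem:approx}. After conjugating the realization by $\gamma^{-1}$, we may assume that $H_B$ preserves $L$. Then $O^+(L)$ contains $\Lambda\rtimes H_B$ for some lattice $\Lambda\subset V_0$.

Since $H^2(H_B;V_0)=0$, the group $\pi_1(B)$ embeds in $V_0\rtimes H_B$ as a discrete cocompact group acting freely on $V_0\otimes\R$. Multiply all translation parts by a large and sufficiently divisible integer. The resulting group lies in $\Lambda\rtimes H_B$ and is long.
\end{proof}

\section{Barriers}\label{sec:barriers}
In this section and the next, fix an integral lattice $L$ and write $\Gamma_0=O^+(L)$. Rational hyperplanes generally run into the cusps, so they are unsuitable as walls for our purposes. We construct the following substitute.

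\begin{defn}
A \emph{barrier} is a closed convex set $X\subset\Hy$, together with a subgroup $\Theta\leq\Gamma_0$ acting cocompactly on $X$ and a partition of $\Hy\setminus X$ into $\Theta$-invariant open sets $X^+$ and $X^-$, each containing a half-space. We call $X^\pm$ the \emph{sides} of $X$.
\end{defn}

\begin{prop}\label{prop:barrier}
Barriers exist for every $n\geq2$.
\end{prop}

We will obtain a barrier from a chamber of a sparse arrangement of hyperplanes that cuts through all the cusps. The first lemma constructs the arrangement. It is important that $m$ does not depend on $D$.

\begin{lemma}\label{lem:sparse}
There is an integer $m$ and a horoball system, with complement $T$, such that the following holds. For every $D>0$ there are locally finite families $\cW_1,\dots,\cW_m$ of hyperplanes, invariant under a finite-index subgroup of $\Gamma_0$, such that
\begin{enumerate}[(i)]
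\item the members of each $\cW_i$ are pairwise disjoint, and no ball of radius $D$ centred in $T$ meets two of them;
\item a member of $\cW_i$ that meets one of the horoballs passes through its centre; and
\item every cusp point lies on $n$ members of $\bigcup_i\cW_i$ whose normals in the horosphere are linearly independent.
\end{enumerate}
\end{lemma}
\begin{proof}
For one cusp point $\Q e$ in each $\Gamma_0$-orbit, choose $n$ vectors of $L\cap e^\perp$ whose images form a basis of $e^\perp/\Q e$. Choose $N$ with $N^2>4q(w)$ for every chosen vector $w$, and let $\Gamma(N)\leq\Gamma_0$ be the principal congruence subgroup. The $\Gamma_0$-orbits of the chosen vectors split into finitely many $\Gamma(N)$-orbits. Let $\cV_1,\dots,\cV_m$ be the corresponding families of co-oriented hyperplanes $w^\perp$. They satisfy (iii). They satisfy (ii) if the horoballs are small enough, because $(w,e)$ is an integer for $w,e\in L$.

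Suppose that $w$ and $w'$ lie in the same $\Gamma(N)$-orbit and that their hyperplanes meet in $\Hy\cup\partial\Hy$. Then $|(w,w')|\leq q(w)$. So $q(w-w')$ is a multiple of $N^2$ lying between $0$ and $4q(w)$, and is therefore zero. It follows that the members of each family are disjoint, and that those through a given cusp point are parallel with matching co-orientations.

Fix one family $\cV$. It remains to find a subfamily that satisfies (i) and passes through the same cusp points. Counting crossings of $\cV$ with sign defines a homomorphism $\phi\colon\Gamma(N)\to\Z$. By the previous paragraph, $\phi$ vanishes on the stabilizer of each member of $\cV$, and is non-zero on the stabilizer of each cusp point lying on a member.

Say that two distinct hyperplanes \emph{conflict} if some ball of radius $D$ centred in $T$ meets both. There are finitely many $\Gamma(N)$-orbits of conflicting pairs in $\cV$. So there is a multiple $N'$ of $N$ such that no member of $\cV$ conflicts with one of its translates under $\Gamma'=\Gamma(N')$.

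Let $x_1,\dots,x_s$ represent the $\Gamma'$-orbits of cusp points lying on members of $\cV$, and choose $W_i\in\cV$ through $x_i$. The elements $\gamma\in\Gamma'$ for which $\gamma W_j$ conflicts with $W_i$ form finitely many double cosets of the stabilizers of these hyperplanes. Hence they all satisfy $|\phi(\gamma)|<b$ for some integer $b$. Choose a prime $p>sb$ such that $\phi$ is non-zero modulo $p$ on the $\Gamma'$-stabilizer of each $x_i$, and put
\[
\cW=\{\gamma W_i \mid 1\leq i\leq s,\ \gamma\in\Gamma',\ \phi(\gamma)\equiv ib \bmod p\}.
\]
This family is invariant under the kernel of $\phi\colon\Gamma'\to\Z/p\Z$. It passes through every point $\gamma x_i$, since we can adjust $\gamma$ by an element fixing $x_i$. If two members $\gamma W_i$ and $\gamma'W_j$ conflict, then $(j-i)b$ is congruent modulo $p$ to an integer of absolute value less than $b$. This forces $i=j$, contrary to the choice of $N'$.
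\end{proof}

Let $\Omega\subset\Hy$ be a closed convex polyhedron with a locally finite set of facets. Each facet cuts off an open half-space, and each component of $\Hy\setminus\Omega$ is a union of such half-spaces. Seen from a point of $\Omega$, each half-space is a round cap in the visual sphere.

\begin{lemma}\label{lem:chains}
For every $k\geq1$ there is $D_k$ with the following property. Suppose that no ball of radius $D_k$ meets more than $k$ of the hyperplanes supporting facets of $\Omega$. Let $y\in\Omega$ and let $A$ be a component of $\Hy\setminus\Omega$. If all the half-spaces making up $A$ have visual radius at most $r$ from $y$, then $A$ has visual diameter at most $4kr$ from $y$.
\end{lemma}
\begin{proof}
Call a finite sequence of distinct half-spaces cut off by facets a \emph{chain} if consecutive terms intersect. It suffices to show that a chain whose largest visual radius is $r$ has visual diameter at most $4kr$.

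Take a counterexample with the fewest terms. Omitting the last term shows that its diameter is at most $(4k+2)r$. Call a term \emph{large} if its radius is at least $r/(2k+2)$. The large caps have radii comparable to $r$ and lie within $(4k+2)r$ of each other. So their hyperplanes all meet one ball whose radius $D_k$ depends only on $k$. Thus there are at most $k$ large terms, and there is at least one.

Deleting the large terms leaves at most $k+1$ shorter chains, each of diameter at most $4kr/(2k+2)$. The whole chain therefore has diameter at most $2kr+2kr$, a contradiction.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:barrier}]
Apply Lemma~\ref{lem:sparse} with $D\geq2D_{2m}$ large. A ball of radius $D$ centred in $T$ meets at most $m$ of the hyperplanes. A fixed neighbourhood of a hyperplane occupies a proportion of a large ball that tends to zero with the radius. So if $D$ is large enough, there is a point $z$ from which every hyperplane cuts off a cap of radius at most $1/(8m)$. Let $\Omega$ be the closed chamber of the arrangement containing $z$.

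A ball of radius $D/2$ that meets $T$ meets at most $m$ hyperplanes. A ball that misses $T$ lies in a horoball. There the members of each family are parallel, so at most two of them support facets of $\Omega$. Hence Lemma~\ref{lem:chains} applies with $k=2m$, and every component of $\Hy\setminus\Omega$ has visual diameter at most $1$ from $z$. The arrangement is invariant under a lattice, so $\Omega$ contains no half-space and its complement is visually dense. It follows that $\Hy\setminus\Omega$ has at least two components. Let $A_0$ be one of them.

By (ii), (iii) and periodicity, $\Omega$ meets each horoball, if at all, in the vertical cone over a Euclidean polytope. These polytopes have uniformly bounded diameter. As $n\geq2$, the part of each horoball outside $\Omega$ is connected and non-empty. So the components of $\Hy\setminus\Omega$ correspond bijectively to those of $\Hy\setminus(\Omega\cap T)$. Let $A\supset A_0$ be the corresponding component and put $Y=\partial A\subset\Omega\cap T$. The stabilizer of $\Omega$ in $\Gamma_0$ acts cocompactly on $\Omega\cap T$, and it permutes the locally finite family of boundaries of complementary components. Hence the subgroup $\Theta$ stabilizing $A$ acts cocompactly on $Y$.

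We claim that $Y$ is quasiconvex. Let $y$ lie on a geodesic joining two points of $Y$, far from both ends. Then $y\in\Omega$. Both ends lie a bounded distance from $A_0$, so $A_0$ has visual diameter greater than $1$ from $y$. By Lemma~\ref{lem:chains}, one of its half-spaces has visual radius greater than $1/(8m)$, so $y$ is a bounded distance from $A$. The geodesic enters and leaves each horoball through a polytope of bounded diameter, so $y$ is also a bounded distance from $\Omega\cap T$. This set is disjoint from $A$, so $y$ is a bounded distance from $\partial A=Y$, as claimed.

The closed convex hull $X$ of $Y$ therefore lies in a bounded neighbourhood of $Y$, and $\Theta$ acts cocompactly on it. Put $X^+=A\setminus X$ and $X^-=\Hy\setminus(A\cup X)$. These sets are $\Theta$-invariant, and they are open because $\partial A\subset X$. Since $X\subset\Omega$, the first contains $A_0$ and the second contains the other components of $\Hy\setminus\Omega$. So each contains a half-space.
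\end{proof}

\section{Covers with prescribed cusps}\label{sec:covers}
The horoball system in the next theorem depends only on $\Gamma_0$. This is what allows us to choose the cusp groups first and the subgroup $\Gamma_1$ afterwards.

\begin{theorem}\label{thm:covers}
There is a horoball system for $\Gamma_0$ with the following property. Let $\Gamma_1\leq\Gamma_0$ have finite index, and let $P_1,\dots,P_s$ be the $\Gamma_1$-stabilizers of representatives for the $\Gamma_1$-orbits of cusp points. For each $j$, let $N_j$ be a long normal subgroup of finite index in $P_j$. Then $\Gamma_1$ has a torsion-free normal subgroup $\Gamma$ of finite index such that $\Gamma\cap P_j=N_j$ for all $j$.
\end{theorem}
\begin{proof}
\emph{Choice of horoballs.} Let $T$ be the complement of some horoball system, and let $X_0$ be a barrier with group $\Theta_0$. For $g\in O^+(q;\Q)$, the set $gX_0$ is a barrier with group $\Gamma_0\cap g\Theta_0g^{-1}$. Some geodesic passes from $X_0^-$ to $X_0^+$, and this is an open condition. The group $O^+(q;\Q)$ is dense in $O^+(q;\R)$, and $T/\Gamma_0$ is compact. So there are finitely many $\Gamma_0$-orbits of barriers and a constant $R$ with the following property:
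\begin{itemize}
\item[$(*)$] every geodesic segment of length $2R$ with midpoint in $T$ has its endpoints on opposite sides of one of these barriers.
\end{itemize}
Now choose a smaller horoball system, lying at distance greater than $R+1$ from $T$ and from all these barriers. Let $T'$ be its complement.

\emph{Coning off the cusps.} Since $N_j$ is long, the quotient of its horosphere by $N_j$ is a closed flat manifold $(B_j,g_j)$ with no closed geodesic of length at most $2\pi$. Choose $c<1$ such that each $(B_j,c^2g_j)$ has injectivity radius at least $\pi$, and so is $\mathrm{CAT}(1)$. As in the Gromov--Thurston $2\pi$ theorem, there is a smooth function $f$ on an interval $[r_0,0]$, with $f',f''>0$ on $(r_0,0]$, such that $f(r)=c\sinh(r-r_0)$ near $r_0$ and $f(r)=e^r$ near $0$.

Give the cone on $B_j$ the metric $dr^2+f(r)^2g_j$. Away from the apex its sectional curvatures lie between $-f''/f$ and $-(f'/f)^2$, so they are bounded above by a negative constant. Near the apex it is the hyperbolic cone on a $\mathrm{CAT}(1)$ space, and so is $\mathrm{CAT}(-1)$ by Berestovskii's theorem \cite[II.3.14]{BH}. The finite group $P_j/N_j$ acts on the cone by isometries.

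Attach the quotients of these cones to the boundary of the orbifold $T'/\Gamma_1$. The result is a compact orbispace with curvature bounded above by some $\kappa<0$, and its fundamental group is
\[
\bar\Gamma=\Gamma_1/\langle\!\langle N_1,\dots,N_s\rangle\!\rangle .
\]
Such an orbispace is developable \cite[III.$\mathcal{G}$.2.15]{BH}. Thus $\bar\Gamma$ acts properly and cocompactly on a $\mathrm{CAT}(\kappa)$ space $Z$, and the local groups inject into $\bar\Gamma$. In particular $\bar\Gamma$ is word-hyperbolic. The groups $P_j/N_j$ inject into it, and so do the finite subgroups of $\Gamma_1$, since each fixes a point of $T'$. There is an equivariant locally isometric covering map from $T'$ onto the complement of the open cones in $Z$.

\emph{Barriers in $Z$.} Let $X$ be one of the chosen barriers, with group $\Theta$. Its $1$-neighbourhood is a convex subset of $T'$. The map from this neighbourhood to $Z$ sends geodesics to local geodesics, so it is an isometric embedding with convex image. Let $\bar X$ be the image of $X$, and let $\bar\Theta$ be the image of $\Theta\cap\Gamma_1$. Then $\bar\Theta$ acts cocompactly on $\bar X$ and is therefore quasiconvex.

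Since $Z$ is simply connected and $\bar X$ is connected, the Mayer--Vietoris sequence shows that the two sides of $\bar X$ in its $1$-neighbourhood extend to a partition of $Z\setminus\bar X$ into two $\bar\Theta$-invariant open sets. A geodesic ray not asymptotic to $\bar X$ eventually stays on one side and moves arbitrarily far from $\bar X$. This partitions $\partial Z\setminus\partial\bar X$ into two $\bar\Theta$-invariant open sets.

Let $u,v\in\partial Z$ be distinct, and let $\sigma$ be the geodesic joining them. The complement of the image of $T$ in $Z$ has bounded components, so $\sigma$ meets this image. Lift a segment of $\sigma$ of length $2R$, centred at such a point, to $T'$. By $(*)$, the geodesic $\sigma$ passes through some $\bar X$ from one side to the other. The distance to $\bar X$ is convex along $\sigma$, so it tends to infinity in both directions. Hence $\bar\Theta$ has codimension one, and $u$ and $v$ lie in different parts of $\partial Z\setminus\partial\bar X$.

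By Theorem~\ref{thm:cubulate}, $\bar\Gamma$ has a torsion-free normal subgroup of finite index. Let $\Gamma$ be its preimage in $\Gamma_1$. Since the finite subgroups of $\Gamma_1$ and the groups $P_j/N_j$ inject into $\bar\Gamma$, the group $\Gamma$ is torsion-free and meets $P_j$ in $N_j$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:realize}]
Write $\cS=\{B_1,\dots,B_r\}$ with $B_1=T^n$. Take $L$ from Lemma~\ref{lem:common} and the horoball system from Theorem~\ref{thm:covers}. Let $\Pi_i\cong\pi_1(B_i)$ be a long subgroup of $\Gamma_0$ fixing a cusp point $x_i$.

Choose an open round ball $E_i$ whose closure lies in the interior of a Dirichlet domain for $\Pi_i$ on $\partial\Hy\setminus\{x_i\}$. Conjugate $\Pi_i$ by a high power of a loxodromic element of $\Gamma_0$ with repelling point in $E_i$, using distinct attracting points for different $i$. This preserves longness, and it lets us assume that the complements of the $E_i$ are pairwise disjoint. By Klein's combination theorem, the $\Pi_i$ now generate their free product $\Pi$. The stabilizer of $x_i$ in $\Pi$ is $\Pi_i$. The group $\Pi$ is geometrically finite, since the prisms over the Dirichlet domains intersect in a finite-sided fundamental polyhedron.

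Each $\Pi_i$ has finite index in the $\Gamma_0$-stabilizer of $x_i$. So Theorem~\ref{thm:gferf} gives a finite-index subgroup $\Gamma_1\supset\Pi$ in which the stabilizer of $x_i$ is exactly $\Pi_i$. If all the $B_i$ are orientable, we may take $\Gamma_1$ to preserve orientation. The groups $\Pi_i$ are pairwise non-isomorphic, so the $x_i$ represent distinct cusps of $\Gamma_1$.

Apply Theorem~\ref{thm:covers} with $N_i=P_i=\Pi_i$ for $2\leq i\leq r$. At $x_1$ and at every other cusp, take $N_j$ to be a large multiple of the translation subgroup of $P_j$. Let $M=\Hy/\Gamma$ be the resulting manifold. As $\Gamma$ is normal in $\Gamma_1$, every cusp of $M$ lying over the $j$-th cusp has fundamental group $N_j$. Hence $\cC(M)=\cS$.

There are $[\Gamma_1:\Gamma]/[P_j:N_j]$ cusps over the $j$-th one. If $r\geq2$, taking the multiples large therefore makes the proportion of tori as small as we like.
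\end{proof}

\section{Torus cusps in high dimensions}\label{sec:torus}
Let $\cG$ be a genus of positive definite reduced lattices of rank $n$. Its \emph{mass} is $\sum 1/|O(K)|$, summed over the isometry classes $K$ in $\cG$. We give each class probability proportional to $1/|O(K)|$. Call an automorphism of $K$ \emph{bad} if it has prime order and fixes a non-zero vector.

\begin{prop}\label{prop:generic}
The probability that $K\in\cG$ has a bad automorphism tends to zero as $n\to\infty$, uniformly in $\cG$.
\end{prop}

Write $\Delta=\prod p^{r_p}$ for the determinant of $\cG$. The operation of replacing $K$ by $K^*\cap p^{-1}K$ and multiplying the form by $p$ preserves automorphism groups. It maps $\cG$ bijectively to a reduced genus in which $r_p$ is replaced by $n-r_p$. So we may assume that $r_p\leq n/2$ for all $p$. Throughout this section $n$ is large, and $C$ denotes an absolute constant that may change from line to line.

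For a subspace $W\subset K\otimes\Q$, put
\[
I(W)=[K:(K\cap W)\oplus(K\cap W^\perp)],
\]
so that $\det(K\cap W)\det(K\cap W^\perp)=I(W)^2\Delta$. We first show that $K$ rarely comes close to splitting.

\begin{lemma}\label{lem:splittings}
Let $1\leq b\leq n/2$, let $\ell\leq n$ be prime and let $J\geq1$. The expected number of $b$-dimensional subspaces $W$ for which $I(W)$ is a power of $\ell$ not exceeding $J$ is at most
\[
(C/n)^{b(n-b)/2}J^{n/2}.
\]
\end{lemma}
\begin{proof}
Fix $K\in\cG$ and put $V_0=K\otimes\Q$. The tangent space to the Grassmannian at a non-degenerate subspace $W$ is $\mathrm{Hom}(W,W^\perp)$, which carries a natural quadratic form. At each place $v$ of $\Q$, this form defines a measure $\nu_v$ on the non-degenerate subspaces of $V_0\otimes\Q_v$. The map $W\mapsto W^\perp$ preserves these measures. Let $\cU_p$ be the set of $b$-dimensional subspaces satisfying the condition on $I(W)$ locally at $p$, and let $S$ be the set of primes dividing $2\ell\Delta$.

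\emph{The real place.} Put $y=(n-b)/2\geq n/4$. The total mass of $\nu_\infty$ is the volume of the real Grassmannian, namely
\begin{equation}\label{eq:real}
\prod_{i=1}^b\frac{\pi^{y}\,\Gamma(i/2)}{\Gamma(y+i/2)}\leq\Big(\frac{\pi^{y+1}}{\Gamma(y)}\Big)^b\leq(C/n)^{b(n-b)/2}.
\end{equation}
The first inequality holds because the beta function is at most $\pi$ when both arguments are at least $1/2$.

\emph{Primes in $S$.} We use the fact that $\F_p^k$ has at most $4p^{j(k-j)}$ subspaces of dimension $j$. Let $\mu$ be the $GL(K_p)$-invariant measure on the Grassmannian that gives mass $p^{-b(n-b)}$ to each residue class modulo $p$. Its total mass is at most $4$.

Write $r=r_p$, and let $d$ and $d'$ be the valuations of $\det(K_p\cap W)$ and $\det(K_p\cap W^\perp)$. The lattice $\mathrm{Hom}(K_p\cap W,K_p/(K_p\cap W))$ has determinant of valuation $br-nd$. So $\nu_p$ has density $p^{(nd-br)/2}$ with respect to $\mu$. Likewise it has density $p^{(nd'-(n-b)r)/2}$ with respect to the analogous measure for $W^\perp$. The two exponents add up to $n$ times the valuation of $I(W)$. Using whichever is smaller at each $W$, we obtain
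\begin{equation}\label{eq:ell}
\nu_\ell(\cU_\ell)\leq8J^{n/2}\qquad\text{and}\qquad\nu_p(\cU_p)\leq8\quad\text{for }p\neq\ell.
\end{equation}

Now suppose that $p\neq\ell$ divides $\Delta$. On $\cU_p$ the two exponents are opposite, so the subspaces for which they are non-zero contribute at most $8p^{-1/2}$. For the remaining subspaces $d=br/n$, which gives $d>0$ and $d>b+r-n$. The lattice $K_p\cap W$ is an orthogonal summand of the reduced lattice $K_p$. Hence its reduction modulo $p$ meets the $r$-dimensional radical of $K/pK$ in dimension $d$. The number of such reductions is at most
\[
16\,p^{d(r-d)+(b-d)(n-b)}=16\,p^{b(n-b)-d(n-b-r+d)}\leq16\,p^{b(n-b)-1}.
\]
Together with \eqref{eq:ell} for $p=2$, this gives
\begin{equation}\label{eq:ram}
\nu_p(\cU_p)\leq32\,p^{-1/2}\qquad\text{for all }p\in S\setminus\{\ell\}.
\end{equation}

\emph{The mean value formula.} The discriminant of $W$ is represented by a positive square-free integer $\delta$ whose prime factors lie in $S$. There are $2^{|S|}$ choices for $\delta$. Fix one, and let $X_\delta$ be the variety of decomposable elements of norm $\delta$ in $\bigwedge^bV_0$. It is a homogeneous space for $G=SO(V_0)$ with stabilizers $SO(W)\times SO(W^\perp)$, and it maps two-to-one onto its image in the Grassmannian.

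We apply Siegel's mean value formula in its adelic form \cite{Weil}. For a function $F$ on $X_\delta(\A)$, it expresses the integral of $\sum_{x\in X_\delta(\Q)}F(g^{-1}x)$ over $G(\Q)\backslash G(\A)$ as a sum over the rational orbits. Each orbit contributes the Tamagawa number of its stabilizer times the integral of $F$ over its adelic orbit. The Tamagawa number of $G$ is $2$, and those of the stabilizers are at most $4$. By the Hasse--Minkowski and Witt theorems, distinct rational orbits lie in distinct adelic orbits. By the product formula, we may compute the Tamagawa measure using the $\nu_v$. So the expected number of subspaces with discriminant $\delta$ is at most
\[
2\nu_\infty(\mathrm{Gr})\cdot\prod_{p\in S}2\nu_p(\cU_p)\cdot\prod_{p\notin S}\frac{|X_\delta(\F_p)|}{p^{b(n-b)}}.
\]
When $b=2$, the last product is taken in increasing order of $p$.

For $p\notin S$ we have $|X_\delta(\F_p)|=|SO_n(\F_p)|/(|SO_b(\F_p)|\,|SO_{n-b}(\F_p)|)$ for the appropriate forms. The standard order formulas show that the factor at $p$ is $1+O(p^{-2})$, with an absolute implied constant, unless $b=2$. In that case there is an additional factor $(1-\chi(p)/p)^{-1}$, where $\chi$ is the character of $\Q(\sqrt{-\delta})$. Since $L(1,\chi)\leq C\log(4\delta)$, the last product is always at most $C\prod_{p\in S}2(1+\log p)$.

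Now sum over $\delta$. By \eqref{eq:ram}, each $p\in S\setminus\{\ell\}$ contributes a factor of at most $256(1+\log p)p^{-1/2}$. This is less than $1$ for large $p$, so the product of these factors is bounded by an absolute constant. By \eqref{eq:ell}, the prime $\ell$ contributes at most $CJ^{n/2}\log n$. The lemma follows from \eqref{eq:real}.
\end{proof}

Let $g$ be a bad automorphism of $K$ of order $\ell$, with fixed subspace $W$. Write $a=\dim W\geq1$ and $n-a=(\ell-1)t$. Note that $\ell\leq n$. Put $K_0=K\cap W$ and $K_1=K\cap W^\perp$. Orthogonal projection embeds $K/(K_0\oplus K_1)$ in $\ell^{-1}K_0/K_0$, and also in $(1-g)^{-1}K_1/K_1$, which has order $\ell^t$. Therefore
\begin{equation}\label{eq:index}
I(W)\ \text{ divides }\ \ell^{\min(a,t)}.
\end{equation}
In particular $I(W)\leq2^{n-a}$. The next lemma handles the automorphisms for which Lemma~\ref{lem:splittings} is too weak.

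\begin{lemma}\label{lem:count}
Fix $\ell$, $a$ and $t$, and put $s=a+t$ and $Q=(4n)^n\Delta$. At most $Q^{8s}$ classes in $\cG$ have a bad automorphism with these invariants.
\end{lemma}
\begin{proof}
Both $K_0$ and $K_1$ have determinant at most $4^n\Delta$. By Minkowski's second theorem, the product of the squared successive minima of either lattice is at most $Q$.

Choose independent $v_1,\dots,v_a\in K_0$ with $\prod|v_i|^2\leq Q$. Choose $w_1,\dots,w_t\in K_1$ in turn, taking $w_j$ as short as possible outside the $\Q[g]$-span of its predecessors. That span has dimension $(\ell-1)(j-1)$, so $\prod|w_j|^{2(\ell-1)}\leq Q$. The vectors $v_i$ and $g^kw_j$, for $0\leq k\leq\ell-2$, form a basis of a $g$-invariant sublattice $K'\subset K$. By Hadamard's inequality, $\det K'\leq Q^2$.

The pair $(K',g)$ is determined by the integers $(v_i,v_j)$ and $(w_i,g^kw_j)$. There are at most $Q^s$ choices for the lengths of the $v_i$ and $w_j$. Given these, the number of choices for the inner products is at most
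\[
\prod_{i,j}3|v_i||v_j|\cdot\prod_{i,j}\big(3|w_i||w_j|\big)^{\ell-1}\leq3^{ns}Q^s\leq Q^{2s}.
\]

The quotient $K/K_0$ is a torsion-free module of rank $t$ over the Dedekind domain $\Z[\zeta_\ell]$, so it has $t+1$ generators. Hence $K/K'$ is a $\Z[g]$-submodule of $(K')^*/K'$ with $s+1$ generators. This leaves at most $Q^{2s+2}$ choices for $K$, and $5s+2\leq8s$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:generic}]
For a bad automorphism as above, put $b=\min(a,n-a)$. We divide into two cases.

Suppose first that $I(W)\leq n^{b/4}$. Apply Lemma~\ref{lem:splittings} to whichever of $W$ and $W^\perp$ has dimension $b$, and sum over $\ell$ and $b$. The probability that $K$ has such an automorphism is at most
\[
n\sum_{b\geq1}(C/n)^{bn/4}\,n^{bn/8},
\]
which tends to zero.

Suppose instead that $I(W)>n^{b/4}$. Since $I(W)\leq2^{n-a}$ and $n\geq16$, we must have $b=a$. Then \eqref{eq:index} gives $\ell^a>n^{a/4}$ and $n^t\geq\ell^t>n^{a/4}$. Hence $\ell>n^{1/4}$, $t\leq2n^{3/4}$ and $a<4t$, so that $s\leq10n^{3/4}$. By Lemma~\ref{lem:count}, the classes with such an automorphism have total mass at most
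\begin{equation}\label{eq:badmass}
n^2\big((4n)^n\Delta\big)^{80n^{3/4}}.
\end{equation}

We compare this with the mass of $\cG$. In the form given by Conway and Sloane \cite{CS}, the mass is
\[
2\pi^{-n(n+1)/4}\prod_{j=1}^n\Gamma(j/2)\prod_p2m_p.
\]
For $p\nmid2\Delta$ we have $2m_p\geq(1+p^{-n/2})^{-1}$. At the other primes, $m_p$ is the product of diagonal factors, bounded below by an absolute constant, and the cross term $p^{r_p(n-r_p)/2}\geq p^{nr_p/4}$. At $p=2$ there is also a type factor, which is at least $2^{-n}$. For large $n$ the mass is therefore at least
\[
e^{-Cn^2}\,n^{n^2/4}\,\Delta^{n/5}.
\]
The ratio of \eqref{eq:badmass} to this quantity tends to zero, uniformly in $\Delta$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:torus}]
Let $M=\Hy/\Gamma$ be arithmetic, and let $L$ be a reduced lattice preserved by $\Gamma_\Q$. For an isotropic vector $e\in V$, let $K_e$ be the image of $L\cap e^\perp$ in $e^\perp/\Q e$. This is a positive definite lattice of rank $n$. Its dual is the image of $L^*\cap e^\perp$, so it is reduced.

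Fix $e$ and a splitting $V=V_0\oplus U$ with $e\in U$, and identify $V_0$ with $e^\perp/\Q e$. Every class in the genus of $K_e$ has the form $hK_e$ with $h\in SO(V_0;\A_f)$. By Proposition~\ref{prop:generic}, for $n\geq n_0$ we can choose $h$ so that $hK_e$ has no bad automorphism. Write $ahL=\gamma L$ as in Lemma~\ref{lem:approx}. The element $a$ preserves the line through $e$ and acts trivially on $V_0$. So for $e'=\gamma^{-1}e$ we have $K_{e'}\cong hK_e$.

By Lemma~\ref{lem:rational}, the holonomy group of the cusp of $M$ at $e'$ acts faithfully on $K_{e'}$. The cusp group acts freely on a horosphere, so each element of the holonomy group has a non-zero fixed vector. If the holonomy group were non-trivial, it would contain a bad automorphism. It is therefore trivial, and this cusp is a torus.
\end{proof}

Corollary~\ref{cor:single} follows from Theorems~\ref{thm:realize} and~\ref{thm:torus}, since $\{B,T^n\}$ is $q$-compatible whenever $B$ appears in the class defined by $q$.

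\section{Incompatible pairs}
Finally, we construct two flat manifolds that are incompatible at the prime $3$ for every form $q$. We use toral extensions \cite{Vasquez}: adding any integral representation of $H_B$ to the holonomy representation of a flat manifold $B$ gives the holonomy representation of another flat manifold.

\begin{proof}[Proof of Theorem~\ref{thm:pairs}]
Put $j=\lceil\log_2n\rceil$. The product of $j$ half-twist flat $3$-manifolds and one third-twist flat $3$-manifold has dimension $3j+3$ and holonomy group $(\Z/2\Z)^j\times\Z/3\Z$. Let $\sigma$ be the two-dimensional rational irreducible representation of $\Z/3\Z$, and put $k=\lfloor(n-3j-3)/2\rfloor$. Choose $k$ distinct characters $\chi$ of $(\Z/2\Z)^j$ that do not occur in the holonomy representation of this product. Extend by the representations $\chi\otimes\sigma$, and by a trivial summand if necessary, to obtain a flat $n$-manifold $B_1$.

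Next choose $d$ of the form $2^i$ or $3\cdot2^i$ with $3n/5\leq d\leq9n/10$. The two-dimensional representation of the dihedral group of order $8$ and the three-dimensional representation of $A_4$ are integral, and both are absolutely irreducible modulo $3$. A product of $O(\log n)$ copies of these groups therefore has a $d$-dimensional integral representation that is irreducible modulo $3$, namely the outer tensor product. Every finite group is the holonomy group of a flat manifold \cite{AK}. So this product is the holonomy group of a flat manifold of dimension $O(\log n)$. Extend by the $d$-dimensional representation and by trivial summands to obtain a flat $n$-manifold $B_2$.

For large $n$, both holonomy representations have at least three trivial summands. A positive definite rational form of rank $n$ represents every positive definite form of rank at most $n-3$. So $B_1$ and $B_2$ have $q$-realizations for every $q$, and they appear in every commensurability class.

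Suppose that they are cusp cross-sections of the same arithmetic manifold. By Lemma~\ref{lem:necessary}, there is a reduced lattice $L\subset V\otimes\Q_3$ preserved by conjugates of both holonomy groups. Let $r_0=\dim L/3L^*$ and $r_1=\dim L^*/L$ be the ranks of its two Jordan constituents, so that $r_0+r_1=n+2$.

Since $2$ is a unit in $\Z_3$, the lattice $L$ is the orthogonal sum of its eigenlattices under $(\Z/2\Z)^j\leq H_{B_1}$. The eigenlattice of each chosen character $\chi$ has rank two and admits a rotation of order three. Its determinant is therefore $3$ times a square, and it contributes $1$ to each of $r_0$ and $r_1$. Hence $r_0,r_1\geq k$, and so
\[
\max(r_0,r_1)\leq n+2-k=n/2+O(\log n).
\]
On the other hand, the $H_{B_2}$-module $L/3L$ has a composition factor of dimension $d$. This factor occurs in $L/3L^*$ or in $3L^*/3L\cong L^*/L$. Thus $\max(r_0,r_1)\geq3n/5$, which is a contradiction for large $n$.
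\end{proof}

\end{document}
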